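\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Large regulators for real quadratic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every finite field, we exhibit real quadratic function fields of arbitrarily large genus $g$ whose regulator is at least $\exp(cg^{1/4})$. Over $\FF_{p^a}$ we also obtain the exponent $a/(a+8)$, which for large $a$ approaches the exponent $1$ required by Gauss's class number one conjecture.
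\end{abstract}

\maketitle

\section{Introduction}

Gauss conjectured that infinitely many real quadratic number fields have class number one. Such fields would have regulator $D^{1/2+o(1)}$, where $D$ is the discriminant, and the regulators that can be proved to occur are much smaller. Yamamoto \cite{Yamamoto} found infinitely many fields with regulator $\gg(\log D)^3$; see \cite{Bernardini} for a recent account. We know of no family whose regulators have been shown to outgrow every power of $\log D$.

For function fields over a finite field $\FF_q$, the divisor class number is much better understood. Arango-Pi\~neros, Chara, Hamakiotes, Kedlaya and Rama \cite{ACHKR} bound the genus of an extension logarithmically in its relative class number, which settles the finiteness questions for imaginary quadratic fields and their generalizations. The real case is different. A separable quadratic extension $F/\FF_q(t)$ is \emph{real} if the infinite place splits into two places $\infty_1,\infty_2$. Its divisor class number then factors as
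\begin{equation}\label{eq:factor}
h_F=R_F\cdot h(\cO_F),
\end{equation}
where $\cO_F$ is the integral closure of $\FF_q[t]$ and the \emph{regulator} $R_F$ is the order of $\infty_1-\infty_2$ in $\Pic^0(F)$. Bounds on $h_F$ do not say how it is shared between the two factors. Gauss's conjecture for function fields asserts that, for fixed $q$, we have $h(\cO_F)=1$ infinitely often. It is open.

The genus $g$ plays the role of $\log D$, so the conjecture requires $R_F$ to be exponential in $g$. In this paper we prove a lower bound that is exponential in a power of $g$. We first do this over $\FF_q(t)$, and then over an arbitrary base field with a rational place. To our knowledge, no superpolynomial bound was previously available for any fixed $q$.

\subsection{Bounds for the regulator}

\begin{theorem}\label{thm:main}
Let $q=p^a$ with $p$ prime. There is a constant $c>0$, depending only on $p$, with the following properties.
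\begin{enumerate}[(a)]
\item Let $Q$ be a sufficiently large power of $p$, and define $F=\FF_q(t,y)$ by
\[
y^2=t^{2Q}+(t^{Q-1}-1)^2\quad(p>2),\qquad\qquad y^2+y=\frac{t^{Q-1}+1}{t^Q+t^{Q-1}+1}\quad(p=2).
\]
Then $F$ is real quadratic of genus $g=Q-1$, and $R_F\geq\exp(cg^{1/4})$.
\item There are real quadratic extensions $F/\FF_q(t)$ of arbitrarily large genus $g$ with
\[
R_F\geq\exp\bigl(cg^{a/(a+8)}\bigr).
\]
\item The fields in (a) and (b) satisfy $h(\cO_F)\leq q^g\exp(-cg^\gamma)$, with $\gamma=1/4$ and $\gamma=a/(a+8)$ respectively.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (a) is proved in \S\ref{sec:allq} and part (b) in \S\ref{sec:largea}. Part (c) follows from \eqref{eq:factor} and Lemma~\ref{lem:classnumber}, after decreasing $c$ and taking $g$ large.
\end{proof}

In particular, given $p$ and $\varepsilon>0$, over any fixed $\FF_{p^a}$ with $a\geq 8/\varepsilon$ the inequality $R_F\geq\exp(g^{1-\varepsilon})$ holds infinitely often. No exponent larger than $1$ is possible, by Lemma~\ref{lem:classnumber}. Since $R_F$ is the order of the pole of the fundamental unit, for $p>2$ part (a) also gives explicit polynomial Pell equations whose least nontrivial solution has degree at least $\exp(cg^{1/4})$.

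The proof forces many different primes to divide $R_F$. To a Frobenius-stable additive subgroup $V\subset\Fbar$ we attach a hyperelliptic curve over $\FF_q$ of genus $\#V-1$. For each nonzero $b\in V$ it maps to a curve $C_b$ of genus $p-1$, and $R_F$ is divisible by the order $r(b)$ of a marked divisor class on $C_b$. The curves $C_b$ form one fixed family, whose parameter can be taken in a large field $\FF_Q$ even though $q$ is fixed. A monodromy calculation shows that every prime $\ell\equiv1\pmod p$ up to a small multiple of $Q^{1/4}$ divides some $r(b)$ with $b\in\FF_Q^\times$. Taking $V=\FF_Q$ gives (a). For (b), we show that a random coset of a subgroup of size $Q^{1/8}$ already captures a positive proportion of these primes up to $Q^{1/8}$. Making the coset part of a Frobenius-stable subgroup costs only a factor $Q^{1/a}$.

The closest earlier work on the conjecture goes in other directions. Madan \cite{Madan} and Schmidt \cite{Schmidt} obtain infinitely many real quadratic fields of class number one by letting $q$ vary. Lachaud and Vl\u{a}du\c{t} \cite{LV} fix certain values of $q$ and let the degree over $\FF_q(t)$ grow. For fixed $q$ and degree two, Le Brigand \cite{LeBrigand} gives many examples in characteristic $2$. Aubry and Blache \cite{AB} verify a necessary condition: the numerator of the zeta function is separable infinitely often. Kadets and Keliher \cite{KK} bound the exponent of $\Pic^0(F)$ from below, but their bounds are at most linear in $g$ and do not concern a prescribed class.

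Several of our tools have precedents. Pries and Ulmer \cite{PU} use Artin--Schreier pullbacks to produce large Mordell--Weil ranks. Hall and Voloch \cite{HV}, following Lang and Trotter, study reductions of a section by Kummer theory and the Chebotarev theorem. Our rank two sheaf is a close relative of the Kloosterman sheaf of Katz \cite{Katz}, and the independence of additive shifts of such sheaves modulo $\ell$ appears in work of Perret-Gentil \cite{PG}. We prove the monodromy statements that we need.

\subsection{The relative problem}

Let $K$ be a function field with constant field $\FF_q$ and a place $\infty$ of degree one. If $\infty$ splits in a quadratic extension $K'/K$, define $R_{K'}$ as before, and let $\cO_K,\cO_{K'}$ be the rings of functions regular away from the places over $\infty$. The relative class number of \cite{ACHKR} is then
\[
h_{K'}/h_K=R_{K'}\cdot h(\cO_{K'})/h(\cO_K).
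\]

\begin{theorem}\label{thm:relative}
Let $q=p^a$ and $\gamma=\max\{1/4,\,a/(a+8)\}$. For every $(K,\infty)$ there are a constant $c_K>0$ and separable quadratic extensions $K'/K$ of arbitrarily large genus $g'$, split at $\infty$, with $R_{K'}\geq\exp(c_K(g')^{\gamma})$.
\end{theorem}

This is deduced from Theorem~\ref{thm:main} in \S\ref{sec:base}.

We do not prove Gauss's conjecture, nor a bound $R_F\geq q^{\delta g}$ for a fixed $q$ and $\delta>0$. The loss in Theorem~\ref{thm:main}(b) arises because we use only one coset inside $V$. To use all of them, one would need to compare $r(b)$ with $r(b')$ when $b'$ is an $\FF_p$-linear combination of Galois conjugates of $b$. The covers that govern such pairs have genus too large for the Weil bound to apply usefully.

\section{General facts}

Throughout, $Q$ is a power of $p$ and implied constants depend at most on $p$. A bar over a variety denotes base change to $\Fbar$. We refer to \cite{Stichtenoth} for the Hurwitz formula, the Weil bound and Castelnuovo's inequality. The last of these says that if a function field of genus $g$ is the compositum of subfields of genera $g_1,g_2$ and indices $n_1,n_2$, then $g\leq n_1g_1+n_2g_2+(n_1-1)(n_2-1)$.

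\subsection{Bounds on class numbers}

The class group of $\cO_F$ is the quotient of $\Pic(F)$ by the classes of $\infty_1$ and $\infty_2$. Since these places have degree one, this gives \eqref{eq:factor}. We record a standard estimate.

\begin{lemma}\label{lem:classnumber}
If $F/\FF_q(t)$ is real quadratic of genus $g\geq2$, then $q^g/\log g\ll h_F\ll q^g\log g$.
\end{lemma}
\begin{proof}
Let $X$ be the corresponding curve and put $e_j=\#X(\FF_{q^j})-q^j-1$. The functional equation gives $\log(h_F/q^g)=\sum_{j\geq1}e_j/(jq^j)$. Use $|e_j|\leq q^j+1$ for $j\leq2\log_2g$, and $|e_j|\leq2gq^{j/2}$ for the remaining $j$. The sum is at most $\log\log(2g)+O(1)$ in absolute value.
\end{proof}

\subsection{A family of curves}

Define $\varphi\in\FF_p(z)$ by
\[
\varphi(z)=\frac{2z}{z^2-1}\quad(p>2),\qquad\qquad\varphi(z)=\frac{z}{z^2+z+1}\quad(p=2).
\]
In both cases $\varphi$ has degree $2$, two simple poles, and zeros at $0$ and $\infty$. It satisfies
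\begin{equation}\label{eq:symmetry}
\varphi(-1/z)=\varphi(z),\qquad\varphi(-z)=-\varphi(z).
\end{equation}

Let $L$ be a separable additive polynomial of degree $n>1$. As a map $\PP^1\to\PP^1$, it is branched only over $\infty$, where $\varphi$ is \'etale. The equation $L(x)=\varphi(z)$ therefore defines a smooth curve $X_L\subset\PP^1\times\PP^1$. It has bidegree $(n,2)$, so it is geometrically connected of genus $n-1$. The fiber over $x=0$ consists of the two rational points
\[
P=(0,0),\qquad P'=(0,\infty).
\]
If $L\in\FF_q[x]$ and we put $t=1/x$, then $\FF_q(X_L)$ is a real quadratic extension of $\FF_q(t)$. Its regulator is the order of $P-P'$.

Taking $L(u)=(u^p-u)/b$ gives a smooth proper family of curves
\[
C_b\colon\ u^p-u=b\varphi(z)
\]
over $B=\Aff^1_{\FF_p}\setminus\{0\}$, with disjoint sections $P_b,P_b'$. For $b\in\Fbar^\times$, let $r(b)$ be the order of $P_b-P_b'$ in $\Pic^0(\overline{C}_b)$. The order of a divisor class does not change under extension of the constant field.

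\subsection{Additive subgroups}

Write $\sigma$ for the $q$-power map on $\Fbar$. The next proof uses Ore's adjoint of an additive polynomial.

\begin{lemma}\label{lem:subgroup}
Let $V\subset\Fbar$ be a $\sigma$-stable additive subgroup of finite order $n>1$. There is a separable additive polynomial $L\in\FF_q[x]$ of degree $n$ such that the regulator of $F_V=\FF_q(X_L)$ is divisible by $r(b)$ for every nonzero $b\in V$. For $V=\FF_Q$ one can take $L=x-x^Q$.
\end{lemma}
\begin{proof}
Write $n=p^m$ and
\[
M(T)=\prod_{b\in V}(T-b)=\sum_{i=0}^m\alpha_iT^{p^i}.
\]
Here $\alpha_i\in\FF_q$, $\alpha_0\neq0$ and $\alpha_m=1$. Put
\[
L(x)=\sum_{i=0}^m\alpha_i^{1/p^i}x^{p^{m-i}}.
\]
This is separable of degree $n$, and equals $x-x^Q$ when $V=\FF_Q$.

Modulo polynomials of the form $A^p-A$ with $A\in\Fbar[x]$ additive, we have $\alpha x^{p^j}\equiv\alpha^{1/p^j}x$. Hence $bL(x)\equiv M(b)^{1/p^m}x$. For nonzero $b\in V$ we can thus write $bL=A_b^p-A_b$ with $A_b$ additive. The map $(x,z)\mapsto(A_b(x),z)$ is a finite morphism $\overline{X}_L\to\overline{C}_b$ taking $P$ to $P_b$ and $P'$ to $P_b'$. Pushing forward divisor classes shows that $r(b)$ divides the order of $P-P'$.
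\end{proof}

\section{Monodromy}

In this section and the next, fix a prime $\ell\equiv1\pmod p$ and a primitive $p$-th root of unity $\zeta\in\FF_\ell$. Note that $\ell$ is odd. All sheaves are \'etale sheaves of $\FF_\ell$-vector spaces.

\subsection{Two local systems}

Let $\cL$ be the Artin--Schreier sheaf on $\Aff^1$. It is the direct summand of the pushforward of $\FF_\ell$ under $u\mapsto u^p-u$ consisting of functions with $f(u+1)=\zeta f(u)$. Evaluation at $u=0$ identifies its stalk at $0$ with $\FF_\ell$. We write $\cL(f)$ for the pullback of $\cL$ by a function $f$.

Let $U\subset\PP^1$ be the complement of the poles of $\varphi$, let $Z=\{0,\infty\}\subset U$, and let $\mathrm{pr}$ denote projection to the $b$-coordinate. Define a sheaf on $B$ by
\[
\cH=R^1\mathrm{pr}_!\,\cL(b\varphi)\qquad\text{(computed on $U\times B$)}.
\]
The cover $C_b\to\PP^1_z$ is totally ramified over the poles of $\varphi$. Therefore $\cH_b$ is the $\zeta$-eigenspace of $u\mapsto u+1$ on $H^1(\overline{C}_b,\FF_\ell)$, and $\cH$ is lisse. The Swan conductor of $\cL(b\varphi)$ is $1$ at each pole, so $\cH$ has rank $2$ by the Grothendieck--Ogg--Shafarevich formula.

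The same construction on $(U\setminus Z)\times B$ gives an extension of $\cH$ by the constant sheaf $\FF_\ell^Z$. The involution $(u,z)\mapsto(u,-1/z)$ acts on this extension. It interchanges the two points of $Z$, and it acts as $-1$ on $\cH$ because the quotient of $C_b$ by it is the $u$-line. Let $\cE$ be its $(-1)$-eigensheaf. We obtain an exact sequence of lisse sheaves on $B$,
\begin{equation}\label{eq:extension}
0\longrightarrow\FF_\ell\longrightarrow\cE\longrightarrow\cH\longrightarrow0,
\end{equation}
in which the constant subsheaf is spanned by $(1,-1)\in\FF_\ell^Z$.

\begin{lemma}\label{lem:split}
Let $b\in\FF_Q^\times$. If $\ell\nmid r(b)$, then the stalk of \eqref{eq:extension} at $b$ splits as a sequence of $\mathrm{Gal}(\Fbar/\FF_Q)$-modules.
\end{lemma}
\begin{proof}
Put $S=\{P_b,P_b'\}$, and choose $f\in\FF_Q(C_b)$ with divisor $r(b)(P_b-P_b')$. The Kummer class of $f$ in $H^1(\overline{C}_b\setminus S,\mu_\ell)$ is Galois invariant and has residues $r(b)$ and $-r(b)$. Cup product with it gives an equivariant functional
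\[
H^1_c(\overline{C}_b\setminus S,\FF_\ell)\longrightarrow H^2_c(\overline{C}_b\setminus S,\mu_\ell)=\FF_\ell.
\]
The boundary map $\FF_\ell^S\to H^1_c(\overline{C}_b\setminus S,\FF_\ell)$ is dual to the residue map. So this functional takes the image of $(1,-1)$ to $\pm2r(b)\neq0$.

By construction, $\cE_b$ lies in the compactly supported $H^1$ of the preimage of $U\setminus Z$ in $\overline{C}_b$. This preimage is open in $\overline{C}_b\setminus S$, so we get an equivariant map $\cE_b\to H^1_c(\overline{C}_b\setminus S,\FF_\ell)$. Since $P_b$ and $P_b'$ are the points over $Z$ with $u=0$, it takes $(1,-1)\in\FF_\ell^Z$ to the image of $(1,-1)\in\FF_\ell^S$. The composite functional on $\cE_b$ is thus nonzero on the constant line, and its kernel is a stable complement.
\end{proof}

\subsection{Fourier transform}

We now work over $\Fbar$. For $\mathcal{K}\in D^b_c(\Aff^1_v,\FF_\ell)$, put
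\[
\FT(\mathcal{K})=R\mathrm{pr}_!\bigl(\mathcal{K}\otimes\cL(bv)\bigr)[1]\in D^b_c(\Aff^1_b,\FF_\ell).
\]
This functor is an equivalence, with inverse given by the same formula with $\zeta^{-1}$ in place of $\zeta$ \cite[Th\'eor\`eme 1.2.2.1]{Laumon}. The proof of inversion uses only base change, the projection formula and the cohomology of $\cL$, so it applies to coefficients in $\FF_\ell$.

As $\mathrm{pr}$ is affine, Artin's theorem \cite[4.1.2]{BBD} shows that $\FT$ and its inverse are both left exact for the perverse $t$-structure. Hence $\FT$ preserves ${}^pD^{\geq0}$ and its left orthogonal, and so is $t$-exact. In particular it takes simple perverse sheaves to simple perverse sheaves.

\begin{lemma}\label{lem:fourier}
The sheaf $\cH$ is geometrically irreducible, and its invariants under inertia at $0$ have dimension one. The sequence \eqref{eq:extension} does not split over $\overline{B}$.
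\end{lemma}
\begin{proof}
The map $\varphi\colon U\to\Aff^1_v$ is a finite separable double cover. Write $\varphi_*\FF_\ell=\FF_\ell\oplus\cG$, where $\cG$ is the $(-1)$-eigensheaf. Then $\cG$ is the middle extension of a lisse sheaf of rank one, so $\cG[1]$ is simple perverse. For $b\neq0$ the sheaf $\cL(bv)$ has no compactly supported cohomology on $\Aff^1$. By the projection formula, $\FT(\cG[1])$ therefore restricts to $\cH[1]$ on $B$.

Since $\FT(\cG[1])$ is simple, $\cH$ is irreducible and $\FT(\cG[1])=j_*\cH[1]$, where $j\colon B\to\Aff^1_b$ is the inclusion. The inertia invariants at $0$ are the stalk
\[
(j_*\cH)_0=H^1_c(\overline{\Aff}^1,\cG)=H^1_c(\overline{U},\FF_\ell).
\]
This has dimension one, because $\overline{U}$ is a projective line with two points removed.

Let $\cG'$ be the extension by zero of the restriction of $\cG$ to $\Aff^1_v\setminus\{0\}$, and let $\delta$ be the skyscraper sheaf $\FF_\ell$ at $v=0$. The stalk $\cG_0$ is one-dimensional, so there is an exact sequence of perverse sheaves
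\[
0\to\delta\to\cG'[1]\to\cG[1]\to0.
\]
Its Fourier transform has the form
\[
0\to\FF_\ell[1]\to\widetilde{\cE}[1]\to j_*\cH[1]\to0,
\]
with $\widetilde{\cE}$ a sheaf on $\Aff^1_b$. By the projection formula again, its restriction to $B$ is the shift of \eqref{eq:extension}. A splitting of \eqref{eq:extension} would give, by adjunction, a nonzero map $\widetilde{\cE}\to j_*\FF_\ell=\FF_\ell$. But
\[
\Hom(\widetilde{\cE},\FF_\ell)=\Hom(\cG'[1],\delta)=0,
\]
because $\cG'$ has zero stalk at $0$.
\end{proof}

\subsection{Monodromy groups}

For $\beta\in\Fbar$, let $\cH^\beta$ and $\cE^\beta$ be the pullbacks of $\cH$ and $\cE$ under $b\mapsto b+\beta$, and put $B_\beta=\Aff^1\setminus\{0,-\beta\}$.

\begin{proposition}\label{prop:monodromy}
The following hold for every prime $\ell\equiv1\pmod p$.
\begin{enumerate}[(a)]
\item The geometric monodromy group of $\cH$ is $\SL_2(\FF_\ell)$.
\item The geometric monodromy group of $\cE$ acts transitively on the vectors outside the constant line.
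\item For $\beta\neq0$, the geometric monodromy group of $\cH\oplus\cH^\beta$ on $B_\beta$ is $\SL_2(\FF_\ell)\times\SL_2(\FF_\ell)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) By \eqref{eq:symmetry}, $\iota(u,z)=(-u,-z)$ is an automorphism of the family $C_b$, with $\iota^2=1$. It interchanges the $\zeta$- and $\zeta^{-1}$-eigenspaces of $H^1(\overline{C}_b,\FF_\ell)$, and these are dual under cup product. (For $p=2$, the map $\iota$ is the identity and $\zeta=\zeta^{-1}$.) The form $(\xi,\eta)\mapsto\xi\cup\iota^*\eta$ on $\cH$ is therefore nondegenerate and alternating. So the geometric monodromy lies in $\SL_2(\FF_\ell)$.

By Lemma~\ref{lem:fourier}, inertia at $0$ fixes exactly one line. It consequently acts nontrivially by unipotent matrices. By irreducibility, the monodromy group contains nontrivial unipotent elements with two different fixed lines. Since $\ell$ is prime, two such elements generate $\SL_2(\FF_\ell)$.

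(b) Let $G$ be the monodromy group. The kernel of $G\to\SL_2(\FF_\ell)$ is a subspace of $\Hom(\cH_b,\FF_\ell)$ stable under $\SL_2(\FF_\ell)$, so it is zero or everything. If it were zero, the element of $G$ over $-1$ would be central. Its $(-1)$-eigenspace would then be a $G$-stable complement to the constant line, contrary to Lemma~\ref{lem:fourier}. So the kernel is everything, and it is transitive on the lifts of each nonzero vector of $\cH_b$. Now apply (a).

(c) The group surjects onto both factors. Since $\cH^\beta$ is unramified at $0$, inertia at $0$ supplies an element $(\tau,1)$ with $\tau$ nontrivial and unipotent. Its conjugates generate $\SL_2(\FF_\ell)\times1$, and the claim follows.
\end{proof}

\section{Bounds on point counts}

We need estimates that are uniform in both $\ell$ and the shift $\beta$.

\begin{lemma}\label{lem:weil}
Let $\beta\in\FF_Q$, and let $Y\to B_\beta$ be a finite \'etale cover over $\FF_Q$ of degree $d$. Suppose that its geometric monodromy factors through that of $\cE\oplus\cE^\beta$. If $Y$ has $\mu$ geometric components, then
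\[
\#Y(\FF_Q)\leq\mu Q+O(d\sqrt{Q}).
\]
If $\mu=1$, then $\#Y(\FF_Q)=Q+O(d\sqrt{Q})$.
\end{lemma}
\begin{proof}
Put $K_0=\Fbar(b)$, and apply the semistable reduction theorem \cite[IX, 3.5--3.6]{SGA7} to the Jacobian of the generic curve $C_b$ over $K_0$. It gives a finite separable extension $K_1/K_0$, depending only on $p$, whose inertia groups act unipotently on the $\ell$-adic $H^1$ for every $\ell\neq p$. By \eqref{eq:extension} they also act unipotently on $\cE$, hence through $\ell$-groups. Thus $\cE$ is tamely ramified over $K_1$.

Let $K_2$ be a compositum of $K_1$ and its translate under $b\mapsto b+\beta$. Its degree over $K_0$ is $O(1)$, and so is its genus, by Castelnuovo's inequality. Both $\cE$ and $\cE^\beta$ are tame over $K_2$.

Let $Y_i$ be a geometric component of $Y$, of degree $d_i$. A compositum of its function field with $K_2$ is a tame extension of $K_2$ of degree at most $d_i$. It is unramified outside the $O(1)$ places over $0,-\beta,\infty$. By the Hurwitz formula it has genus $O(d_i)$, and hence so does $Y_i$. The smooth completion of $Y_i$ adds at most $3d_i$ points. Only components defined over $\FF_Q$ have rational points, and applying the Weil bound to each of them proves both claims.
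\end{proof}

For $b\in\FF_Q^\times$, let $w_\ell(b)$ be the number of nonzero Frobenius-fixed vectors of $\cH_b$ that have no Frobenius-fixed lift to $\cE_b$. Here Frobenius is taken over $\FF_Q$. Put $w_\ell(0)=0$. By Lemma~\ref{lem:split},
\begin{equation}\label{eq:detect}
w_\ell(b)>0\quad\Longrightarrow\quad\ell\mid r(b).
\end{equation}

\begin{proposition}\label{prop:moments}
With sums taken over $b\in\FF_Q$, we have
\begin{enumerate}[(a)]
\item $\sum_bw_\ell(b)=(1-1/\ell)Q+O(\ell^2\sqrt{Q})$;
\item $\sum_bw_\ell(b)^2\leq2\ell Q+O(\ell^4\sqrt{Q})$;
\item $\sum_bw_\ell(b)w_\ell(b+\beta)\leq Q+O(\ell^4\sqrt{Q})$ for every $\beta\in\FF_Q^\times$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $Y_1\to B$ be the finite \'etale cover whose fibers are the nonzero vectors of $\cH$. Let $Y_2\to B$ be the one whose fibers are the vectors of $\cE$ outside the constant line. They have degrees $\ell^2-1$ and $\ell^3-\ell$, and both are geometrically connected by Proposition~\ref{prop:monodromy}. Let $\nu_i(b)$ be the number of $\FF_Q$-points of $Y_i$ over $b$.

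Frobenius acts on the $\ell$ lifts of a fixed vector of $\cH_b$ by a translation, so it fixes all of them or none. Therefore
\[
w_\ell(b)=\nu_1(b)-\nu_2(b)/\ell.
\]
Lemma~\ref{lem:weil}, applied to $Y_1$ and $Y_2$, gives (a).

For the other parts we use $0\leq w_\ell(b)\leq\nu_1(b)$. The group $\SL_2(\FF_\ell)$ has $2(\ell-1)$ orbits on pairs of nonzero vectors: dependent pairs are classified by their ratio, and independent pairs by their determinant. So $Y_1\times_BY_1$ has $2(\ell-1)$ geometric components, and Lemma~\ref{lem:weil} gives (b).

By Proposition~\ref{prop:monodromy}(c), the fiber product over $B_\beta$ of $Y_1$ and its translate is geometrically connected. Its degree is less than $\ell^4$, so Lemma~\ref{lem:weil} gives (c).
\end{proof}

\section{Proofs of the regulator bounds}

We will use the prime number theorem for arithmetic progressions in the form
\begin{equation}\label{eq:primes}
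\sum_{\ell\leq H,\ \ell\equiv1\ (\mathrm{mod}\ p)}\log\ell\sim\frac{H}{p-1}\qquad(H\to\infty).
\end{equation}

\subsection{Arbitrary $q$}\label{sec:allq}

We prove Theorem~\ref{thm:main}(a). Take $V=\FF_Q$ in Lemma~\ref{lem:subgroup}, so that $L=x-x^Q$ and $F=F_V$ has genus $Q-1$.

To identify $F$, recall that $t=1/x$. For $p>2$, the equation $L=\varphi(z)$ gives $(Lz-1)^2=1+L^2$, and we put $y=t^Q(Lz-1)$. For $p=2$, the function $y=(z+1)L/(1+L)$ satisfies $y^2+y=L/(1+L)$. These are the equations in the theorem.

There is a constant $c_0>0$, depending only on $p$, such that the sum in Proposition~\ref{prop:moments}(a) is positive whenever $\ell\leq c_0Q^{1/4}$. By \eqref{eq:detect}, every prime $\ell\equiv1\pmod p$ in this range divides $r(b)$ for some $b\in\FF_Q^\times$. By Lemma~\ref{lem:subgroup}, it divides $R_F$. Now \eqref{eq:primes} gives $\log R_F\gg Q^{1/4}$ for large $Q$. \qed

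\subsection{The exponent $a/(a+8)$}\label{sec:largea}

We prove Theorem~\ref{thm:main}(b). Let $k$ be a large power of $p$, and put
\[
Q=q^k,\qquad H=Q^{1/8}.
\]
On $\FF_Q$ we have $(\sigma-1)^k=\sigma^k-1=0$. So $\sigma$ is a unipotent $\FF_p$-linear map, and it has stable subspaces of every dimension. Fix a stable subspace $V_0\subset\FF_Q$ whose order $N$ satisfies $H\leq N<pH$.

Choose $\theta\in\FF_Q$ uniformly at random. For each prime $\ell\leq H$ with $\ell\equiv1\pmod p$, define
\[
W_\ell(\theta)=\sum_{\beta\in V_0}w_\ell(\theta+\beta).
\]
Since $\ell\geq3$ and $\ell^2/\sqrt{Q}\leq Q^{-1/4}$, Proposition~\ref{prop:moments}(a) gives
\[
\mathbb{E}[W_\ell]\geq N/2
\]
once $k$ is large. Next expand $W_\ell^2$ as a sum over pairs of elements of $V_0$. Apply Proposition~\ref{prop:moments}(b) to the equal pairs and (c) to the others. As $\ell^4\leq\sqrt{Q}$ and $\ell\leq N$, we obtain
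\[
\mathbb{E}[W_\ell^2]\ll\ell N+N^2\ll N^2.
\]
The Cauchy--Schwarz inequality then yields
\[
\Pr[W_\ell>0]\geq\frac{\mathbb{E}[W_\ell]^2}{\mathbb{E}[W_\ell^2]}\gg1,
\]
uniformly in $\ell$ and $k$. Multiply by $\log\ell$, sum over $\ell$ and use \eqref{eq:primes}. It follows that some $\theta\in\FF_Q$ satisfies
\begin{equation}\label{eq:goodtheta}
\sum_{\ell\,:\,W_\ell(\theta)>0}\log\ell\gg H.
\end{equation}

Fix this $\theta$, and put
\[
V=V_0+\FF_p\theta+\FF_p\sigma(\theta)+\dots+\FF_p\sigma^{k-1}(\theta).
\]
This group is $\sigma$-stable and contains $\theta+V_0$. Since $p^k=Q^{1/a}=H^{8/a}$, its order $n$ satisfies
\[
H\leq n\leq Np^k<pH^{(a+8)/a}.
\]
The field $F=F_V$ of Lemma~\ref{lem:subgroup} has genus $g=n-1$, which tends to infinity with $k$. If $W_\ell(\theta)>0$, then $w_\ell(b)>0$ for some nonzero $b\in V$. By \eqref{eq:detect} and Lemma~\ref{lem:subgroup}, $\ell$ then divides $R_F$. From \eqref{eq:goodtheta} we conclude that
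\[
\log R_F\gg H\gg g^{a/(a+8)}.\qquad\qed
\]

\subsection{Arbitrary base field}\label{sec:base}

We prove Theorem~\ref{thm:relative}. By Riemann--Roch, there is a function $t\in K$ whose only pole is at $\infty$ and has order $e$ prime to $p$. Then $K/\FF_q(t)$ is separable of degree $e$.

Let $F/\FF_q(t)$ be a field given by Theorem~\ref{thm:main}, with $\log R_F\gg g^\gamma$ and with $g$ larger than the genus $g_K$ of $K$. Then $F$ does not embed in $K$, so $K'=KF$ is a separable quadratic extension of $K$.

The field $F$ has two embeddings over $\FF_q(t)$ into $\FF_q((1/t))$, which lies in the completion of $K$ at $\infty$. Hence $\infty$ splits in $K'$ into two places of degree one, lying over $\infty_1$ and $\infty_2$ respectively. The norm from $K'$ to $F$ takes their difference to $\infty_1-\infty_2$, so $R_F$ divides $R_{K'}$. Finally, the Hurwitz formula and Castelnuovo's inequality give
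\[
g\leq g'\leq eg+2g_K+e-1.
\]
The theorem follows on letting $g$ tend to infinity. \qed

\end{document}
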